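\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{\indent Theorem}[section]
\newtheorem{defn}[theorem]{\indent Definition}
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{coro}[theorem]{\indent Corollary}
\newtheorem{proposition}[theorem]{\indent Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gal}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\dlog}{dlog}

\title{Undecidability of Relative Unirationality and Failure of Sylow Reduction in Noether's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be a finite group and $\C(G)$ be the fixed field of its regular representation. We prove that no algorithm decides, for a finite $2$-group $G$ mapping onto $\Gamma=D_4\times D_4$, whether $\C(G)$ is unirational over $\C(\Gamma)$. Equivalently, it is undecidable whether the associated embedding problems are solvable over all fields containing $\C$. We also construct a solvable group $G$ such that $\C(P)$ is rational for every Sylow subgroup $P$, while $\C(G)$ is not even retract rational. Both proofs use valuations whose residue characteristic divides the order of $G$.
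\end{abstract}

\section{Introduction}

Let $K$ be a field and $G$ be a finite group. Let $G$ permute the variables $x_g$ $(g\in G)$ by left translation, and write $K(G)=K(x_g:g\in G)^G$. Noether's problem asks whether $K(G)$ is rational over $K$. Its purpose is to parametrize the Galois extensions with group $G$. The answer is affirmative for many small $p$-groups, where the question is reduced to monomial actions of a quotient group (see \cite{KP}), and for the alternating groups \cite{STZ}. It is negative in general, even for $K=\C$ \cite{Sa2,Bo,Pe}.

A general solution would naturally proceed by two reductions: from $G$ to its quotients, and from $G$ to its Sylow subgroups. This paper examines both.

A surjection $\pi:G\to\Gamma$ embeds $\C(\Gamma)$ in $\C(G)$ through $x_\gamma\mapsto\sum_{\pi(g)=\gamma}x_g$. The weakest rationality property of this extension is unirationality, which is no longer automatic. It holds if and only if $\pi$ has the \emph{lifting property}: for every field $F\supset\C$, every homomorphism from the absolute Galois group of $F$ to $\Gamma$ lifts to $G$ (Lemma \ref{l2.5}).

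As for Sylow subgroups, Merkurjev \cite{Me} introduced $p$-retract rationality, a version of retract rationality that ignores extensions of degree prime to $p$. It holds for $\C(G)$ whenever $\C(P)$ is rational for a Sylow $p$-subgroup $P$.

Both reductions are understood in commutative situations.

\begin{theorem}[Merkurjev and Scavia \cite{MS}]\label{t1.1}
Let $\pi:G\to\Gamma$ be a surjection of finite groups with abelian kernel $A$. Then $\pi$ has the lifting property if and only if its class in $H^2(\Gamma,A)$ is a sum of classes $\operatorname{cor}_H^\Gamma(a\cup\chi)$, where $H$ is a subgroup of $\Gamma$, $a\in A^H$ and $\chi\in H^2(H,\Z)$.
\end{theorem}

\begin{theorem}[Scavia \cite{Sc}]\label{t1.2}
An algebraic torus, or the classifying space of a group of multiplicative type, is retract rational if and only if it is $p$-retract rational for every prime $p$.
\end{theorem}

Theorem \ref{t1.1} is a finite group-theoretic test. Our main result says that no such test exists once the kernel may have nilpotency class two.

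\begin{theorem}\label{t1.3}
Let $\Gamma=D_4\times D_4$. There is no algorithm which, given a finite $2$-group $G$ and a surjection $\pi:G\to\Gamma$, decides whether the following equivalent conditions hold:
\begin{enumerate}
\item[{\rm(i)}] $\C(G)$ is unirational over $\C(\Gamma)$;
\item[{\rm(ii)}] $\pi$ has the lifting property.
\end{enumerate}
This remains true if $G$ is required to be a subgroup of a direct power of $D_4$.
\end{theorem}

The input in Theorem \ref{t1.3} is only a homomorphism of finite groups. No field element or polynomial is given. We stress that the theorem concerns the extension $\C(G)/\C(\Gamma)$. We do not know whether the rationality of $\C(G)$ over $\C$ is decidable.

The same method shows that the reduction to Sylow subgroups fails for Noether's problem itself.

\begin{theorem}\label{t1.4}
There is a finite solvable group $G$, whose order is divisible only by the primes $2$ and $3$, satisfying the following.
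\begin{enumerate}
\item[{\rm(i)}] $\C(P)$ is rational over $\C$ for every Sylow subgroup $P$ of $G$.
\item[{\rm(ii)}] $K(G)$ is not retract rational for any field $K$ of characteristic $0$.
\item[{\rm(iii)}] Over some finitely generated extension of $\C$, the $G$-torsors fall into uncountably many $R$-equivalence classes.
\end{enumerate}
\end{theorem}

Scavia asked in \cite{Sc} whether Theorem \ref{t1.2} holds for all varieties. Fiammengo and L\"uders \cite{FL} recently gave a counterexample of dimension seven. Theorem \ref{t1.4} answers the question for classifying spaces of finite groups, the setting for which $p$-retract rationality was introduced. Unramified cohomology, used in \cite{Sa2,Bo,Pe}, cannot detect such an example, because (i) forces it to vanish.

Here is the idea. Over a valued field of residue characteristic $p$, a Kummer class modulo $p$ reduces to a logarithmic differential form, and a split symbol reduces to a pair of proportional forms. This goes back to Bloch and Kato \cite{BK}. We show that the ratios of such forms obey polynomial equations that can be prescribed by the choice of $G$. Recovering field operations from Steinberg relations is an idea of birational anabelian geometry, and Proposition \ref{p3.1} is an elementary relative of the results of \cite{BT,BRT}. The Diophantine model in Section 3 is a variant of that of Kim and Roush \cite{KR}; see \cite{Ei} for positive characteristic. The five quaternion symbols in Section 4 follow Saltman's example \cite{Sa2}. Differential forms in characteristic $p$ were introduced into rationality questions by Koll\'ar \cite{Ko}, and they are used in \cite{AV,FL}.

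Section 2 collects the tools common to both proofs. Theorem \ref{t1.3} is proved in Section 3 and Theorem \ref{t1.4} in Section 4. Section 5 contains applications, including Hilbert's tenth problem for homogeneous spaces.

\medskip
Standing Notations. We write $\Gal_F$ for the absolute Galois group of a field $F$. Homomorphisms from $\Gal_F$ are continuous and need not be surjective. The dihedral and quaternion groups of order $8$ are $D_4$ and $Q_8$. The group of upper unitriangular $3\times3$ matrices over $\F_p$ is $H_p$, and $\lambda,\lambda':H_p\to\F_p$ are the entries $(1,2)$ and $(2,3)$. Thus $H_2=D_4$. If $F$ contains a fixed primitive $p$-th root of unity $\zeta_p$, we identify $\Hom(\Gal_F,\F_p)$ with $F^\times/F^{\times p}$, and $(a,b)_p\in\Br(F)$ denotes the symbol of degree $p$.

For $c\in F\cup\{\infty\}$, the homomorphism $\lc_c:F(s)^\times\to F^\times$ takes the first nonzero coefficient of the Laurent expansion in $s-c$ (in $1/s$ if $c=\infty$).

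Two $G$-torsors over $F$ are \emph{directly $R$-equivalent} if they are the fibres at $0$ and $\infty$ of a $G$-torsor over an open subset of $\PP^1_F$. This relation generates $R$-equivalence.

\section{Preliminaries}

We begin with four known results.

\begin{theorem}[{\cite[Theorem 1]{HK}}]\label{t2.1}
Let $V$ and $V'$ be complex representations of a finite group $G$, with $V$ faithful. Then $\C(V\oplus V')^G$ is rational over $\C(V)^G$.
\end{theorem}

\begin{theorem}[see \cite{GS} and {\cite[\S9]{GMS}}]\label{t2.2}
Let $p$ be a prime, $F$ be a field containing $\zeta_p$, and $a,b\in F^\times$.

{\rm(i)} The following are equivalent: $(a,b)_p=0$; $b$ is a norm from $F(\sqrt[p]{a})$; there is $\rho:\Gal_F\to H_p$ with $\lambda\rho=a$ and $\lambda'\rho=b$.

{\rm(ii)} Let $w$ be a discrete valuation of $F$ with residue characteristic different from $p$, and let $w(b)=0$. The residue of $(a,b)_p$ at $w$ vanishes if and only if $p$ divides $w(a)$ or $b$ reduces to a $p$-th power.

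{\rm(iii)} A $p$-torsion class in $\Br(F(s))$ whose residues vanish at all closed points of $\PP^1_F$ comes from $\Br(F)$.

{\rm(iv)} Let $p=2$ and $C$ be the conic $ax^2+by^2=z^2$. The kernel of $\Br(F)\to\Br(F(C))$ is generated by $(a,b)_2$.
\end{theorem}

The last condition in (i) appears because the class of the central extension $H_p\to\F_p^2$ is $\lambda\cup\lambda'$.

\begin{theorem}[Denef \cite{De}]\label{t2.3}
Let $\cO$ be the ring of integers of a quadratic field. No algorithm decides whether a polynomial with integer coefficients has a zero with coordinates in $\cO$.
\end{theorem}

\begin{theorem}[Saltman \cite{Sa1}]\label{t2.4}
If $\C(G)$ is retract rational, then some $G$-torsor over an open subset of a complex affine space specializes to every $G$-torsor over every field $F\supset\C$. In particular, all $G$-torsors over $F$ are $R$-equivalent.
\end{theorem}

The next lemma is standard.

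\begin{lemma}\label{l2.5}
A surjection $\pi:G\to\Gamma$ of finite groups has the lifting property if and only if $\C(G)$ is unirational over $\C(\Gamma)$.
\end{lemma}

\begin{proof}
Let $V\to V'$ be the linear surjection of regular representations that induces $\C(\Gamma)\subset\C(G)$. Let $Y$ be the quotient by $\Gamma$ of the free locus of $V'$. Let $X$ be the quotient by $G$ of the part of the free locus of $V$ lying over it. A point $y\in Y(F)$ defines $\rho_y:\Gal_F\to\Gamma$ up to conjugacy, and $\rho_y$ lifts if the fibre $X_y$ has an $F$-point.

If the generic fibre is unirational, then $X\to Y$ has a section over a dense open set $Y^0$. For any $\rho:\Gal_F\to\Gamma$, the twist of $V'$ by $\rho$ is an $F$-vector space by Hilbert's Theorem 90. So $\rho$ is conjugate to $\rho_y$ for some $y\in Y^0(F)$, and it lifts.

Conversely, let $y$ be the generic point and twist $V\to V'$ by a lift of $\rho_y$. We get a surjection of vector spaces over $\C(\Gamma)$, and $y$ is the image of a rational point of the target. The preimage of that point is an affine space which dominates $X_y$.
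\end{proof}

For a prime $p$, fix a valuation $v:\C^\times\to\Q$ with $v(p)=1$ and with uncountable residue field $k$. To obtain one, take the Gauss extension of the $p$-adic valuation for a transcendence basis of $\C/\Q$ and extend it to $\C$. The field $k$ is algebraically closed of characteristic $p$.

\begin{defn}\label{d2.6}\rm
A \emph{$p$-valued field} is a field $F\supset\C$ with an extension $v:F^\times\to\Q$ of this valuation. Let $\kappa$ be its residue field. For $f\in F^\times$, the \emph{reduction} $\bar f\in\kappa^\times$ is the residue of $f/p^{v(f)}$, where $p^q$ denotes the positive real power. The map $f\mapsto\bar f$ is a homomorphism.
\end{defn}

We write $\dlog:\kappa^\times/\kappa^{\times p}\to\Omega^1_\kappa$ for the map $f\mapsto df/f$.

\begin{lemma}\label{l2.7}
Let $F$ be a $p$-valued field and $a,b\in F^\times$. If $(a,b)_p=0$, then $\dlog\bar a$ and $\dlog\bar b$ are linearly dependent over $\kappa$.
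\end{lemma}

\begin{proof}
We may assume that $v(a)=0$. We may also assume $\bar a\notin\kappa^p$, since otherwise $d\bar a=0$. Then $b$ is the norm of an element $\sum_{i=0}^{p-1}u_ia^{i/p}$ with $u_i\in F$. After multiplying $b$ by some $p^q$, we have $\min_i v(u_i)=0$. Let $c_i\in\kappa$ be the residue of $u_i$.

The norm form is congruent to $\sum a^iu_i^p$ modulo $p$. Moreover $\sum\bar a^ic_i^p\ne0$, because $1,\bar a,\ldots,\bar a^{p-1}$ are linearly independent over $\kappa^p$. Hence $\bar b=\sum\bar a^ic_i^p$, and $d\bar b\in\kappa\,d\bar a$.
\end{proof}

\begin{defn}\label{d2.8}\rm
Let $L$ and $\kappa$ be fields, $M$ be a subgroup of $L^\times$, and $\theta$ be a homomorphism from $M$ to a $\kappa$-vector space. We say that $\theta$ is \emph{Steinberg at} $f\in L\setminus\{0,1\}$ if $f,1-f\in M$ and the vectors $\theta(f)$, $\theta(1-f)$ are linearly dependent. If in addition $\theta(f)\ne0$, write $\theta(1-f)=\alpha\,\theta(f)$ and define
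\[
\phi(f)=\frac{\alpha}{\alpha-1}\in\kappa\cup\{\infty\}.
\]
\end{defn}

For $L=\kappa$ and $\theta(f)=df/f$ we get $\phi(f)=f$. In general $\phi(f)\ne1$, and $\phi(f)=0$ if and only if $\theta(1-f)=0$. If both $\theta(f)$ and $\theta(1-f)$ are nonzero, then $\phi(1-f)=1-\phi(f)$.

\begin{lemma}\label{l2.9}
Suppose that $\theta$ is Steinberg at $f$, $g$, $fg$ and $u=(1-f)/(1-fg)$, and that $\theta(f)$ and $\theta(g)$ are linearly independent. Then $\phi(fg)=\phi(f)\phi(g)$ unless $\{\phi(f),\phi(g)\}=\{0,\infty\}$.
\end{lemma}

\begin{proof}
Put $X=\theta(f)$ and $Y=\theta(g)$. Write $\theta(1-f)=\alpha X$, $\theta(1-g)=\beta Y$ and $\theta(1-fg)=\gamma(X+Y)$. Since $1-u=f(1-g)/(1-fg)$,
\[
\theta(u)=(\alpha-\gamma)X-\gamma Y,\qquad
\theta(1-u)=(1-\gamma)X+(\beta-\gamma)Y.
\]
These vectors are dependent, so $\gamma(\alpha+\beta-1)=\alpha\beta$. If $\alpha+\beta=1$, then $\{\alpha,\beta\}=\{0,1\}$, which is the excluded case. Otherwise
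\[
(\gamma:\gamma-1)=\bigl(\alpha\beta:(\alpha-1)(\beta-1)\bigr)
\]
in $\PP^1(\kappa)$, as required.
\end{proof}

\begin{defn}\label{d2.10}\rm
For a subset $\cS$ of $L\setminus\{0,1\}$, let $M_\cS\subset L^\times$ be generated by the elements $f$ and $1-f$ with $f\in\cS$. Suppose that $\cS$ is finite and that a prime $p$ is fixed. The space $W=\Hom(H_p^\cS,\F_p)$ has a basis $\lambda_f,\lambda'_f$ $(f\in\cS)$, given by $\lambda,\lambda'$ on the factor with index $f$. Define a surjection
\[
\varepsilon:W\to M_\cS/M_\cS^p,\qquad
\lambda_f\mapsto f,\quad \lambda'_f\mapsto1-f.
\]
For $F\supset\C$, a homomorphism $\rho:\Gal_F\to H_p^\cS$ induces $\rho^*:W\to F^\times/F^{\times p}$.
\end{defn}

\section{Proof of Theorem \ref{t1.3}}

We first show that a homomorphism which is Steinberg everywhere determines a place.

\begin{proposition}\label{p3.1}
Let $\theta$ be defined on $L^\times$ and Steinberg at every element of $L\setminus\{0,1\}$. Suppose that there are $t_1,t_2\in L^\times$ such that $\theta(t_1),\theta(t_2)$ are linearly independent and $\tau_i=\phi(t_i)\ne0,\infty$. Then there is a place $\Phi:L\to\kappa\cup\{\infty\}$ with $\Phi(f)=\phi(f)$ whenever $\theta(f)\ne0$.
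\end{proposition}

\begin{proof}
Define $\Phi(0)=0$. For $f\ne0$, define $\Phi(f)=\phi(f)$ if $\theta(f)\ne0$, and $\Phi(f)=\phi(t_1f)/\tau_1$ if $\theta(f)=0$. Note that $\Phi(1)=1$.

\medskip
Step 1. We show that $\Phi(t_if)=\tau_i\Phi(f)$ for $f\in L^\times$. Let $\{i,j\}=\{1,2\}$.

Suppose first that $\theta(f)$ and $\theta(t_if)$ are nonzero. If $\theta(f)\notin\kappa\,\theta(t_i)$, apply Lemma \ref{l2.9}. Otherwise apply it to the pairs $(f,t_j)$, $(t_jf,t_i)$ and $(t_if,t_j)$. This gives
\[
\tau_j\phi(t_if)=\phi(t_it_jf)=\tau_i\tau_j\phi(f).
\]

If $\theta(f)=0$, the first case gives $\tau_2\phi(t_1f)=\phi(t_1t_2f)=\tau_1\phi(t_2f)$, and the claim follows from the definition of $\Phi$.

If $\theta(t_if)=0$, the two preceding cases give
\[
\tau_j\Phi(t_if)=\Phi(t_it_jf)=\tau_i\Phi(t_jf)=\tau_i\tau_j\Phi(f).
\]

Step 2. We show that $\Phi(fg)=\Phi(f)\Phi(g)$ unless $\{\Phi(f),\Phi(g)\}=\{0,\infty\}$. By Step 1 we may multiply $f$ by $1$ or $t_1$ to arrange $\theta(f)\ne0$. We may then multiply $g$ by $1$, $t_1$ or $t_2$ to arrange $\theta(g)\notin\kappa\,\theta(f)$. Now use Lemma \ref{l2.9}.

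It follows that $\Phi(1/f)=1/\Phi(f)$ and $\Phi(-1)^2=1$.

\medskip
Step 3. We show that $\Phi(1-f)=1-\Phi(f)$. We may assume $f\ne0,1$.

\textit{Case 1.} Both $\theta(f)$ and $\theta(1-f)$ are nonzero. The identity was noted after Definition \ref{d2.8}. In particular $\Phi(1-t_i)=1-\tau_i\ne0,\infty$.

\textit{Case 2.} Exactly one of them is zero. By symmetry let $\theta(1-f)=0$, so that $\Phi(f)=0$. Put $g_i=-t_if/(1-t_i)$. Since $\tau_i\ne\infty$, the vector $\theta(t_i/(1-t_i))$ is a nonzero multiple of $\theta(t_i)$. Thus $\theta(g_1)\ne\theta(g_2)$, and we may choose $i$ with $\theta(g_i)\ne0$. Step 2 gives $\Phi(g_i)=0$, so $\theta(1-g_i)=0$.

The element $e=t_i(1-f)$ satisfies $1-e=(1-t_i)(1-g_i)$. Therefore $\theta(e)=\theta(t_i)$ and $\theta(1-e)=\theta(1-t_i)$. Hence $\Phi(e)=\tau_i$, and $\Phi(1-f)=1$.

\textit{Case 3.} Both are zero. Write $t=t_1$, $\tau=\tau_1$ and $w=(1-f)/(1-t)$. Then
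\[
1-w=\Bigl(1-\frac1{1-t}\Bigr)\Bigl(1-\frac ft\Bigr).
\]
The map $\theta$ is nonzero on each of $w$, $1/(1-t)$ and $f/t$, so Cases 1 and 2 apply to these elements. We obtain
\[
1-\frac{\Phi(1-f)}{1-\tau}=\frac{\tau}{\tau-1}\Bigl(1-\frac{\Phi(f)}{\tau}\Bigr),
\]
which is the desired identity.

\medskip
Step 4. Step 3, applied to $1/(1-t)$, gives $\Phi(t/(t-1))=\tau/(\tau-1)$. Hence $\Phi(-1)=-1$. Let $f,g\in L^\times$ have finite values. After interchanging them, we may assume that $\Phi(g/f)$ is finite. Then
\[
\Phi(f+g)=\Phi(f)\bigl(1+\Phi(g/f)\bigr)=\Phi(f)+\Phi(g).
\]
Together with Step 2, this shows that $\Phi$ is a place.
\end{proof}

For the rest of this section, $p=2$ and $\Gamma=D_4\times D_4$. Give $K=\C(t_1,t_2)$ the Gauss valuation, with residue field $\kappa=k(t_1,t_2)$. Since $(t_i,1-t_i)_2=0$, we may fix a homomorphism
\[
\rho_0:\Gal_K\to\Gamma,
\]
defined over $\Q(t_1,t_2)$, whose $i$-th component has characters $t_i$ and $1-t_i$. These four classes are independent modulo squares, so $\rho_0$ is surjective.

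\begin{proposition}\label{p3.2}
Let $R_1,\ldots,R_m\in\Z[t_1,t_2][X_0,\ldots,X_n]$ be nonzero forms in $X_0,\ldots,X_n$. One can compute from them a subgroup $G$ of a direct power of $D_4$ and a homomorphism $\pi:G\to\Gamma$ with the following properties.
\begin{enumerate}
\item[{\rm(i)}] If the forms have a common zero in $\PP^n(K)$ with $X_0\ne0$, then $\pi$ is surjective and has the lifting property.
\item[{\rm(ii)}] If $\rho_0$ lifts to $G$, then the forms have a common zero in $\PP^n(\kappa)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L=\Q(t_1,t_2,x_1,\ldots,x_n)$ be a rational function field. Put $x_0=1$ and $r_l=R_l(x_0,\ldots,x_n)$. We consider sets $\cS\subset L\setminus\{0,1\}$ containing all the elements $t_ir_l$ and $t_ix_a/x_b$, where $i=1,2$ and $0\le a,b\le n$. In particular $t_1,t_2\in\cS$.

\medskip
Step 1. Choice of $\cS$.

Let $\kappa'$ be a field containing $\F_2(t_1,t_2)$, and $e_1,e_2$ be the standard basis of $\kappa'\oplus\kappa'$. A \emph{solution} for $\cS$ over $\kappa'$ is a homomorphism $\theta:M_\cS\to\kappa'\oplus\kappa'$ such that
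\begin{enumerate}
\item[(a)] $\theta$ is Steinberg at every element of $\cS$;
\item[(b)] $\theta(t_i)=e_i/t_i$ and $\theta(1-t_i)=e_i/(t_i-1)$ for $i=1,2$;
\item[(c)] $\theta(1-t_ir_l)=0$ for all $i$ and $l$.
\end{enumerate}
Condition (b) gives $\phi(t_i)=t_i$. For a solution, define
\[
z_{ab}=\phi(t_ix_a/x_b)/t_i,
\]
where $i$ is the least index with $\theta(t_ix_a/x_b)\ne0$. Such an index exists because $\theta(t_1)\ne\theta(t_2)$. Note that $z_{bb}=1$. Call $\theta$ \emph{good} if, for some $b$, the values $z_{0b},\ldots,z_{nb}$ are finite and form a common zero of $R_1,\ldots,R_m$.

Every solution for $\cS=L\setminus\{0,1\}$ is good. Indeed, let $\Phi$ be the place of Proposition \ref{p3.1}. On $\Z[t_1,t_2]$ it is reduction modulo $2$, and $z_{ab}=\Phi(x_a/x_b)$. For each $l$, one of $\theta(t_1r_l)$, $\theta(t_2r_l)$ is nonzero, so (c) gives $\Phi(r_l)=0$. Choose $b$ so that all the values $\Phi(x_a/x_b)$ are finite. These include $\Phi(1/x_b)$. Then
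\[
R_l(z_{0b},\ldots,z_{nb})=\Phi(r_l)\,\Phi(1/x_b)^{\deg R_l}=0.
\]

Now regard the coordinates of the vectors $\theta(f)$, $f\in L^\times$, as constant symbols in the theory of fields containing $\F_2(t_1,t_2)$. Being a solution for $L\setminus\{0,1\}$ is a list of polynomial equations in these symbols. Being good is one quantifier-free sentence. By the compactness theorem, this sentence follows from finitely many of the equations. So there is a \emph{finite} $\cS$ all of whose solutions, over all fields $\kappa'$, are good.

Such a set can be computed. For a finite $\cS$, factorization in $L$ gives a presentation of $M_\cS$. The solutions which are not good then form an explicit constructible set over $\F_2(t_1,t_2)$, and elimination theory decides whether it is geometrically empty. We enumerate the finite sets $\cS$ until this happens, and fix the resulting $\cS$.

\medskip
Step 2. Definition of $G$.

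Let $\overline M$ be the quotient of $M_\cS/M_\cS^2$ by the subgroup generated by all $1-t_ir_l$. Let $W_0$ be the kernel of the surjection $W\to\overline M$ induced by $\varepsilon$. Define
\[
G=\bigcap_{\chi\in W_0}\operatorname{Ker}\chi\ \subset\ D_4^\cS,
\]
and let $\pi$ be the projection to the factors with indices $t_1$ and $t_2$. A homomorphism $\rho:\Gal_F\to D_4^\cS$ takes values in $G$ if and only if $\rho^*$ factors through $\overline M$.

\medskip
Step 3. Proof of (ii).

A lift $\rho$ of $\rho_0$ gives a composite
\[
\theta:M_\cS\to\overline M\xrightarrow{\ \rho^*\ }K^\times/K^{\times2}
\to\kappa^\times/\kappa^{\times2}
\xrightarrow{\ \dlog\ }\kappa\,dt_1\oplus\kappa\,dt_2 .
\]
It satisfies (a) by Theorem \ref{t2.2}(i) and Lemma \ref{l2.7}. It satisfies (b) because $\pi\rho=\rho_0$, and (c) by the definition of $\overline M$. Hence it is good, which gives a common zero over $\kappa$.

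\medskip
Step 4. Proof of (i).

Let $(1:z_1:\cdots:z_n)$ be a common zero over $K$. Let $F\supset\C$, and let $(\rho_1,\rho_2):\Gal_F\to\Gamma$ be given. Choose representatives $a_i,b_i\in F^\times$ of $\lambda\rho_i,\lambda'\rho_i$. Since $(a_i,b_i)_2=0$ and $F$ is infinite, the equation $a_iu^2+b_iw^2=1$ has a solution with $uw\ne0$. Thus there is $c_i\in F\setminus\{0,1\}$ with $c_i\equiv a_i$ and $1-c_i\equiv b_i$ modulo squares.

Define a homomorphism
\[
\sigma:L^\times\subset K(x_1,\ldots,x_n)^\times\longrightarrow
K^\times\subset F(t_1,t_2)^\times\longrightarrow F^\times .
\]
The first arrow takes leading coefficients successively at $x_a=z_a$. The second does so at $t_i=c_i$, with $t_1,t_2$ regarded as indeterminates over $F$. Then
\[
\sigma(t_i)=c_i,\qquad \sigma(1-t_i)=1-c_i,\qquad \sigma(1-t_ir_l)=1.
\]

Each map $\lc$ carries a pair of one of the forms $(u,1-u)$, $(u,1)$, $(1,u)$, $(u,-u)$ to a pair of one of these forms. Therefore $(\sigma(f),\sigma(1-f))_2=0$ for every $f\in\cS$. Choose a homomorphism $\Gal_F\to D_4$ with characters $\sigma(f)$ and $\sigma(1-f)$ for each $f\in\cS$, taking $\rho_i$ when $f=t_i$. Their product $\rho$ has $\rho^*$ factoring through $\overline M$. So $\rho$ is a lift to $G$.

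In particular $\rho_0$ lifts, and therefore $\pi$ is surjective.
\end{proof}

Proposition \ref{p3.2} has a hypothesis in characteristic $0$ and a conclusion in characteristic $2$. We therefore need an undecidable family of projective systems which behaves in the same way in both characteristics.

Let $E$ be the elliptic curve $y^2+xy=x^3-x^2-2x-1$. It has discriminant $-7^3$, complex multiplication by $\cO=\Z[(1+\sqrt{-7})/2]$, and ordinary reduction at $2$. Its endomorphism ring is thus $\cO$ over both $\C$ and $k$.

Let $k_0$ be either of these fields. Put $K'=k_0(E\times E)$, and let $P_1,P_2\in E(K')$ be the projections. Every $A\in E(K')$ is uniquely a sum $a_1P_1+a_2P_2+A_0$ with $a_i\in\cO$ and $A_0\in E(k_0)$. Write $[A]=(a_1,a_2)$, and write $A\parallel B$ if $\det([A],[B])=0$.

\begin{lemma}\label{l3.3}
Let $A,B\in E(K')$. Write $x(A)=\alpha_1/\alpha_0$ and $x(B)=\beta_1/\beta_0$ in homogeneous coordinates on $\PP^1$. Then $A\parallel B$ if and only if the equation
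\[
\beta_0\bigl(\alpha_0^2u_0^3+\alpha_0\alpha_1u_1^3+\alpha_1^2u_2^3
-3\alpha_0\alpha_1u_0u_1u_2\bigr)=\alpha_0^2\beta_1u_3^3
\]
has a solution in $\PP^3(K')$.
\end{lemma}

\begin{proof}
If $A\parallel B$, the image of $(A,B):E\times E\to E\times E$ has dimension at most one. So $A$ and $B$ are defined over a subfield of transcendence degree at most one over $k_0$. A cubic form in four variables over such a field has a nontrivial zero, by Tsen's theorem.

Otherwise $(A,B)$ is an isogeny followed by a translation. Put $a=x(A)$ and $b=x(B)$, which lie in $K'^\times$. The ramification indices of an isogeny equal $1$ in characteristic $0$ and are powers of $2$ in characteristic $2$. In both cases they are prime to $3$.

Let $D$ be an irreducible component of the preimage of the origin under $A$. It is a translate of an elliptic curve, and $B|_D$ is not constant. Since $x$ has a double pole at the origin, the order of $a$ along $D$ is prime to $3$. For the same reason $b|_D$ has a pole of order prime to $3$, so it is not a cube. By Theorem \ref{t2.2}(ii), $(a,b)_3\ne0$.

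The equation says that the norm of $u_0+u_1a^{1/3}+u_2a^{2/3}$ equals $bu_3^3$. As $a$ is not a cube and $b$ is not a norm, it has no nontrivial solution.
\end{proof}

\begin{proposition}\label{p3.4}
From a polynomial $D$ with integer coefficients one can compute nonzero forms $R_1,\ldots,R_m\in\Z[t_1,t_2][X_0,\ldots,X_n]$ such that the following are equivalent:
\begin{enumerate}
\item[{\rm(i)}] $D$ has a zero over $\cO$;
\item[{\rm(ii)}] the forms have a common zero in $\PP^n(K)$;
\item[{\rm(iii)}] the forms have a common zero in $\PP^n(\kappa)$.
\end{enumerate}
\end{proposition}

\begin{proof}
With extra unknowns, rewrite $D=0$ as a system of equations of the types $y_i=1$, $y_i+y_j=y_l$ and $y_iy_j=y_l$. For each $y_i$ take unknown points $A_i,B_i\in E(K')$ subject to
\[
A_i\parallel P_1,\qquad B_i\parallel P_2,\qquad A_i+B_i\parallel P_1+P_2.
\]
These conditions mean that $[A_i]=(y_i,0)$ and $[B_i]=(0,y_i)$ for some $y_i\in\cO$. The three types of equations become, respectively,
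\[
A_i+P_2\parallel P_1+P_2,\qquad
A_i+A_j+B_l\parallel P_1+P_2,\qquad
P_1+B_i\parallel A_j+B_l.
\]
For either choice of $k_0$, this system is solvable if and only if (i) holds.

Let $\Lambda$ be the localization of $\Z[t_1,t_2]$ at the prime ideal $(2)$. Let $\Lambda'=\Lambda[s_1,s_2]$, where $P_i=(t_i,s_i)$ satisfies the equation of $E$. Then $\Lambda'$ is free of rank four over $\Lambda$, and
\[
\Lambda'\otimes_\Lambda K=\C(E\times E),\qquad
\Lambda'\otimes_\Lambda\kappa=k(E\times E).
\]

Introduce all sums of points occurring above as new unknowns, using fixed equations for the graph of addition on $E$ over $\Z_{(2)}$. Replace each relation $\parallel$ by the equation of Lemma \ref{l3.3}, in a new copy of $\PP^3$. We get explicit multihomogeneous equations over $\Lambda'$, and the Segre embedding turns them into homogeneous ones.

Finally, expand each variable and each equation in a basis of $\Lambda'$ over $\Lambda$. Clear denominators, which are units of $\Lambda$, and discard zero forms. The resulting forms have a nontrivial common zero over $K$ (resp.\ $\kappa$) exactly when the system is solvable for $k_0=\C$ (resp.\ $k_0=k$).
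\end{proof}

\begin{proof}[\indent Proof of Theorem \ref{t1.3}]
The two conditions are equivalent by Lemma \ref{l2.5}.

Given $D$, compute the forms of Proposition \ref{p3.4}. Apply Proposition \ref{p3.2} with each of the $n+1$ variables in the role of $X_0$. This gives homomorphisms $\pi_j:G_j\to\Gamma$ for $0\le j\le n$. Discard those which are not surjective.

If $D$ has a zero over $\cO$, some remaining $\pi_j$ has the lifting property. Conversely, if $\rho_0$ lifts to some $G_j$, then the forms have a common zero over $\kappa$, so $D$ has a zero over $\cO$. An algorithm for the lifting property would therefore contradict Theorem \ref{t2.3}.
\end{proof}

\section{Proof of Theorem \ref{t1.4}}

In this section all valued fields are $3$-valued, $k$ has characteristic $3$, and $(a,b)$ stands for $(a,b)_2$.

The group $G$ will couple a $2$-group with a $3$-group. Along a rational curve, wild ramification of the $3$-part keeps a certain quaternion class constant. The nonvanishing of this class in turn keeps the wild ramification constant. The coupling comes from a group of order $96$.

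Write $SL_2(\F_3)=Q_8\rtimes C_3$, where $C_3$ is cyclic of order $3$. Let
\[
Z=\bigl(D_4\times SL_2(\F_3)\bigr)/\langle(-1,-1)\rangle
\]
be the central product. The characters $\lambda,\lambda'$ of $D_4$ and a surjection $\eta:SL_2(\F_3)\to\F_3$ induce $(\lambda,\lambda',\eta):Z\to\F_2^2\times\F_3$, with kernel $Q_8$. So a homomorphism $\Gal_F\to Z$ has \emph{characters} $a,b\in F^\times/F^{\times2}$ and $e\in F^\times/F^{\times3}$.

\begin{lemma}\label{l4.1}
Let $F\supset\C$ and $a,b,e\in F^\times$.

{\rm(i)} If $e$ is a cube or $(a,b)=0$, then some $\rho:\Gal_F\to Z$ has characters $a,b,e$.

{\rm(ii)} If $F$ is $3$-valued and such a $\rho$ exists, then $\bar e$ is a cube or $(\bar a,\bar b)=0$.
\end{lemma}

\begin{proof}
(i) If $(a,b)=0$, use the subgroup $D_4\times C_3$ of $Z$. Suppose that $e$ is a cube. Let $\delta,\delta'$ be generators of $D_4$ dual to $\lambda,\lambda'$, and let $q,q'$ generate $Q_8$. In $Z$ the elements $\delta q$ and $\delta'q'$ commute and have order dividing $4$. Compose the resulting map $(\Z/4)^2\to Z$ with the Kummer characters of $\sqrt[4]{a}$ and $\sqrt[4]{b}$.

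(ii) We may replace $F$ by its henselization. Since the value group is divisible, the inertia group is a normal pro-$3$ subgroup of $\Gal_F$ \cite[\S5.3]{EP}. Suppose that $\bar e$ is not a cube. Then $F(\sqrt[3]{e})/F$ has an inseparable residue extension, so the inertia group has nontrivial image in $Z$.

Thus $\rho(\Gal_F)$ normalizes a subgroup of order $3$. After conjugation it lies in the normalizer of $C_3$, which is $D_4\times C_3$. Hence $(a,b)=0$. Scale $a$ and $b$ to be units and reduce a primitive solution of $ax^2+by^2=z^2$. This gives $(\bar a,\bar b)=0$.
\end{proof}

We now define $G$. From here on, $E$ denotes the elliptic curve
\[
y(1-y)=x^2(1-x),
\]
which has discriminant $-11$. Let $L=\Q(E\times E)$, with coordinates $(x_1,y_1)$ and $(x_2,y_2)$. For $(x,y,z)=(x_1,y_1,x_2)$ and for $(x,y,z)=(x_2,y_2,x_1)$, consider the pairs
\begin{equation}\label{eq4.1}\tag{4.1}
\{z,x\},\quad \{zx,x\},\quad \{zx^2,1-x\},\quad \{z,y\},\quad \{zy,1-y\}.
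\end{equation}
Let $\cS$ consist of the elements $f$, $g$, $fg$ and $(1-f)/(1-fg)$, for these ten pairs $\{f,g\}$ in the order written. Put $P=H_3^\cS$, and let $W$ and $\varepsilon$ be as in Definition \ref{d2.10}. Let $\chi_1,\ldots,\chi_r$ be a basis of $W_0=\operatorname{Ker}\varepsilon$, and put $\psi=\lambda_{x_1}$.

Let $U=\F_2^4$, with coordinate functions $\ell_1,\ldots,\ell_4$. Let $(\mu_j,\nu_j,\eta_j)$, $1\le j\le r+5$, be the following triples of characters:
\begin{gather*}
(\ell_1,\ell_3,\psi),\quad(\ell_1,\ell_4,\psi),\quad(\ell_2,\ell_3,\psi),\quad(\ell_2,\ell_4,\psi),\\
(\ell_1+\ell_3,\ell_2+\ell_4,\psi),\qquad(\ell_1,\ell_2,\chi_i)\quad(1\le i\le r).
\end{gather*}
Define $G$ to be the subgroup of $U\times P\times Z^{r+5}$ consisting of all $(u,g,(z_j))$ with
\[
\lambda(z_j)=\mu_j(u),\qquad\lambda'(z_j)=\nu_j(u),\qquad\eta(z_j)=\eta_j(g)
\]
for every $j$. It is an extension of $U\times P$ by $Q_8^{r+5}$, so it is solvable. Its Sylow $2$-subgroup is the kernel $Q$ of $G\to P$, and its Sylow $3$-subgroups are isomorphic to $P$.

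\begin{proposition}\label{p4.2}
The fields $\C(P)$ and $\C(Q)$ are rational over $\C$.
\end{proposition}

\begin{proof}
By Theorem \ref{t2.1}, it suffices to find a faithful multiplicity-free representation with rational quotient in each case.

\textit{Case 1.} The group $P$.

The group $H_3$ has a faithful irreducible representation on $\C^3$. The quotient $\C^3/H_3$ is birational to $(\PP^2/H_3)\times\PP^1$, which is rational by Castelnuovo's theorem. Take one such representation for each factor of $P$.

\textit{Case 2.} The group $Q$.

Let $U$ act on $V_0=\C^4$ by changes of sign. Embed $D_4$ and $Q_8$ in $GL_2(\C)$, and let $z_j=(\delta,q)$ act on $V_j=M_2(\C)$ by $m\mapsto\delta mq^{-1}$. For $j\ge1$ the $V_j$ are irreducible and pairwise non-isomorphic. The sum $V=V_0\oplus\bigoplus_{j\ge1}V_j$ is faithful.

The variety $V_j/Q_8$ is birational to $GL_2/Q_8$, which is a $\mathbb G_m$-torsor over $PGL_2/(Q_8/\{\pm1\})$. Identify $PGL_2$ with $SO(\mathfrak{sl}_2)$. Then $Q_8/\{\pm1\}$ is the diagonal subgroup for an orthonormal basis, and this is the stabilizer of the associated flag. So $PGL_2/(Q_8/\{\pm1\})$ is an open subset of the three-dimensional variety of flags in $\mathfrak{sl}_2$. This description is $U$-equivariant, where $U$ acts linearly on $\mathfrak{sl}_2$ through conjugation by $D_4$.

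Consider the generic fibre of $V/Q\to V_0/U$. By Hilbert's Theorem 90, it is birational to a product of copies of $\mathbb G_m$ and flag varieties of vector spaces over $\C(V_0)^U$. It is therefore rational. Since $V_0/U$ is rational, so is $V/Q$.
\end{proof}

A \emph{datum} over a field $F$ is a tuple $\xi=(\sigma,a,b,c,d)$, where $\sigma:W\to F^\times/F^{\times3}$ is a homomorphism and $a,b,c,d\in F^\times/F^{\times2}$. Any homomorphism of multiplicative groups of fields transports data. In this way we obtain the reduction $\bar\xi$ of a datum over a valued field. We also obtain the data $\xi_0=\lc_0(\xi)$ and $\xi_\infty=\lc_\infty(\xi)$ from a datum over a rational function field.

A $G$-torsor over $F\supset\C$ defines a datum through the characters of $P$ and the characters $\ell_1,\ldots,\ell_4$. Suppose that $F$ is $3$-valued. By Lemmas \ref{l2.7} and \ref{l4.1}(ii), the reduction of this datum is \emph{admissible}, in the following sense:
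\begin{enumerate}
\item[(A)] $\dlog\sigma(\lambda_f)$ and $\dlog\sigma(\lambda'_f)$ are linearly dependent for all $f\in\cS$;
\item[(B)] if $\sigma(\psi)\ne1$, then $(a,c)=(a,d)=(b,c)=(b,d)=(ac,bd)=0$;
\item[(C)] if $(a,b)\ne0$, then $\sigma$ is trivial on $W_0$.
\end{enumerate}

\begin{defn}\label{d4.3}\rm
Let $\kappa\supset k$ be a field with two fixed derivations $\partial_1,\partial_2$. Suppose that a datum over $\kappa$ has $\sigma$ trivial on $W_0$. Then $\sigma$ induces a map $M_\cS\to\kappa^\times/\kappa^{\times3}$. Let $\theta:M_\cS\to\kappa\oplus\kappa$ be its composite with $h\mapsto(\partial_1h/h,\partial_2h/h)$. We call the datum \emph{rigid} if, in addition,
\begin{enumerate}
\item[(R1)] $(a,b)\ne0$;
\item[(R2)] $\theta(f)$ and $\theta(g)$ are linearly independent for each pair in \eqref{eq4.1};
\item[(R3)] $\theta(1-f)\notin\F_3\,\theta(f)$ for $f\in\{x_1,y_1,x_2,y_2\}$.
\end{enumerate}
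Its \emph{signature} is the list of the eight vectors $\theta(f)$, $\theta(1-f)$ occurring in (R3).
\end{defn}

Conditions (R2) and (R3) depend only on these eight vectors.

\begin{lemma}\label{l4.4}
Let $\xi$ be an admissible datum over $\kappa(s)$. If $\xi_0$ is rigid, then $\xi_\infty$ is rigid and has the same signature.
\end{lemma}

\begin{proof}
Step 1. We show that $(a,b)$ is a nonzero constant class.

Condition (R2) for $\xi_0$ implies $\sigma(\psi)\ne1$. So the five symbols in (B) vanish, and hence $(a,b)=(c,d)$.

Let $w$ be the valuation at a closed point of $\PP^1_\kappa$. If $w(a)$ and $w(b)$ are both even, or $w(c)$ and $w(d)$ are both even, then $(a,b)$ is unramified at $w$. Otherwise change generators in $\langle a,b\rangle$ and in $\langle c,d\rangle$ so that $w(a),w(c)$ are odd and $w(b),w(d)$ are even. This does not alter $(a,b)$, since $-1$ is a square, and we still have $(b,c)=0$. Represent $b$ by a unit at $w$. By Theorem \ref{t2.2}(ii) it reduces to a square, so $(a,b)$ is again unramified at $w$.

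By Theorem \ref{t2.2}(iii), $(a,b)$ comes from a class $\beta\in\Br(\kappa)$. Over $\kappa((s^{1/2}))$, every element of $\kappa(s)^\times$ equals its leading coefficient modulo squares, and $\Br(\kappa)$ injects into the Brauer group of this field. Hence $\beta=(\lc_0a,\lc_0b)\ne0$. In the same way $\beta=(\lc_\infty a,\lc_\infty b)$.

Thus $\xi_\infty$ satisfies (R1). Moreover $(a,b)\ne0$, so $\sigma$ is trivial on $W_0$ by (C).

\medskip
Step 2. We show that the values $\phi(x_i)$ and $\phi(y_i)$ lie in $\kappa$.

Extend $\partial_1,\partial_2$ to $\kappa(s)$ by $\partial_is=0$, and define $\theta:M_\cS\to\kappa(s)\oplus\kappa(s)$ as in Definition \ref{d4.3}. For $h\in\kappa(s)^\times$, the function $\partial_ih/h$ is regular at $0$ and $\infty$. Its values there are the logarithmic derivatives of $\lc_0h$ and $\lc_\infty h$. So $\theta$ specializes to the maps attached to $\xi_0$ and $\xi_\infty$. In particular $\theta$ inherits (R2) and (R3) from $\xi_0$. By (A), it is Steinberg at every element of $\cS$.

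By (R3), the values $\phi(x_i)$ and $\phi(y_i)$ are different from $0$, $1$ and $\infty$. Apply Lemma \ref{l2.9} to the five pairs in \eqref{eq4.1}. Since $zx^2(1-x)=zy(1-y)$ in $L$, we get
\[
\phi(z)\phi(x)^2\bigl(1-\phi(x)\bigr)=\phi(z)\phi(y)\bigl(1-\phi(y)\bigr).
\]
Therefore $(\phi(x_i),\phi(y_i))\in E(\kappa(s))$ for $i=1,2$. The curve $E$ is smooth of genus one in characteristic $3$, so $E(\kappa(s))=E(\kappa)$.

\medskip
Step 3. We show that the eight vectors do not depend on $s$.

Let $f\in\{x_1,y_1,x_2,y_2\}$. By Step 2 and (R3), $\theta(1-f)=\alpha\,\theta(f)$ with $\alpha\in\kappa\setminus\F_3$. Represent $\sigma(\lambda_f)$ and $\sigma(\lambda'_f)$ by $h=e\prod q^{n_q}$ and $h'=e'\prod q^{n'_q}$, where $e,e'\in\kappa^\times$ and $q$ runs over the monic irreducible polynomials. Then
\[
\frac{\partial_ih}{h}=\frac{\partial_ie}{e}+\sum_q n_q\frac{\partial_iq}{q}.
\]
This is the partial fraction expansion, because $\deg\partial_iq<\deg q$. Comparison with the expansion for $h'$ gives $n'_q\partial_iq=\alpha\, n_q\partial_iq$. As $\alpha\notin\F_3$, we have $n_q\partial_iq=0$ for every $q$.

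So $\theta(f)$ and $\theta(1-f)$ have coordinates in $\kappa$, and their values at $0$ and $\infty$ agree.
\end{proof}

\begin{lemma}\label{l4.5}
Let $F$ be a $3$-valued field with residue field $\kappa$. Suppose that the datum of a $G$-torsor over $F$ has rigid reduction. Then every $R$-equivalent torsor has rigid reduction with the same signature.
\end{lemma}

\begin{proof}
It is enough to treat direct $R$-equivalence. Let $\xi$ be the datum over $F(t)$ of a torsor which is defined near $0$ and $\infty$. The data of its two fibres are $\xi_0$ and $\xi_\infty$. Represent the finitely many classes in $\xi$ by nonzero polynomials in $F[t]$.

For $q\in\Q$, define
\[
v_q\Bigl(\sum c_it^i\Bigr)=\min_i\bigl(v(c_i)+iq\bigr).
\]
This makes $F(t)$ a $3$-valued field with residue field $\kappa(s)$, where $s$ is the residue of $t/3^q$. The reduction of $\sum c_it^i$ is the sum of the terms $\bar c_is^i$ for which the minimum is attained.

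Choose rational numbers $q_1>\cdots>q_m$, with $m\ge1$, including every $q$ at which the minimum is attained more than once for one of our polynomials. Let $\xi^{(j)}$ be the reduction of $\xi$ at $v_{q_j}$. It is admissible. At $q_j$, the least minimizing index is the one that minimizes for $q$ slightly above $q_j$. The greatest is the one that minimizes for $q$ slightly below $q_j$. Consequently
\[
\xi^{(1)}_0=\overline{\xi_0},\qquad
\xi^{(j)}_\infty=\xi^{(j+1)}_0\quad(1\le j<m),\qquad
\xi^{(m)}_\infty=\overline{\xi_\infty}.
\]
Apply Lemma \ref{l4.4} to $\xi^{(1)},\ldots,\xi^{(m)}$ in turn.
\end{proof}

\begin{proof}[\indent Proof of Theorem \ref{t1.4}]
Part (i) is Proposition \ref{p4.2}. We prove (iii) next.

Let $F_1=\C(E\times E)(a,b,c,d)$, where $a,b,c,d$ are indeterminates. Let $F$ be the function field of the product of the five conics over $F_1$ attached to the symbols in (B). Define $\kappa_1$ and $\kappa$ in the same way, with $k$ in place of $\C$.

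The field $F$ is built from $\C$ by adjoining indeterminates and roots of quadratic equations which remain irreducible in characteristic $3$. Using Gauss valuations, we make $F$ a $3$-valued field with residue field $\kappa$. Since $\kappa$ is separably generated over $k(x_1,x_2)$, the derivations $\partial/\partial x_i$ extend to derivations $\partial_i$ of $\kappa$.

The six symbols formed from two of $a,b,c,d$ are linearly independent in $\Br(\kappa_1)$, as one sees by taking residues. By Theorem \ref{t2.2}(iv), the kernel of $\Br(\kappa_1)\to\Br(\kappa)$ is generated by
\[
(a,c),\quad(a,d),\quad(b,c),\quad(b,d),\quad(a,b)+(c,d).
\]
Hence $(a,b)\ne0$ in $\Br(\kappa)$.

Let $P_1,P_2\in E(F)$ be the projections and let $\tau\in E(\C)$. The point $(P_1+\tau,P_2)$ defines an embedding $\iota:L\to F$. Since $(\iota f,1-\iota f)_3=0$, there is $\rho:\Gal_F\to P$ with $\rho^*(\lambda_f)=\iota f$ and $\rho^*(\lambda'_f)=1-\iota f$ for all $f\in\cS$. Then $\rho^*$ is trivial on $W_0$. The classes $a,b,c,d$ define a homomorphism $\Gal_F\to U$.

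For the five triples involving $\psi$, the quaternion symbol vanishes over $F$. For the other triples, the cubic character is trivial. So Lemma \ref{l4.1}(i) supplies the components in $Z$, and we obtain a $G$-torsor $T_\tau$ over $F$.

Let $\bar\tau\in E(k)$ be the reduction of $\tau$. The reductions of $\iota x_i$ and $\iota y_i$ are the coordinates of $\bar P_1+\bar\tau$ and $\bar P_2$. They are functions on the $i$-th factor of $E\times E$. Their differentials are nonzero, because $dx\ne0$ and $(1-2y)\,dy=2x\,dx$ on $E$ in characteristic $3$. This gives (R2). Condition (R3) holds because $\dlog(1-h)=\frac{h}{h-1}\dlog h$, and each of these functions $h$ is nonconstant. We have already checked (R1).

Thus $T_\tau$ has rigid reduction, and its signature determines
\[
(\phi(x_1),\phi(y_1))=\bar P_1+\bar\tau.
\]
The map $E(\C)\to E(k)$ is surjective, and $E(k)$ is uncountable. Lemma \ref{l4.5} now proves (iii).

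By Theorem \ref{t2.4}, $\C(G)$ is not retract rational. Suppose that $K(G)$ were retract rational for some field $K$ of characteristic $0$. The retraction would be defined over a finitely generated subfield of $K$, and such a field embeds in $\C$. This contradiction proves (ii).
\end{proof}

\section{Applications}

The absolute Galois group of $\C(t)$ is projective, so every embedding problem over $\C(t)$ is solvable. With two variables the question becomes undecidable.

\begin{coro}\label{c5.1}
Let $K=\C(t_1,t_2)$ and $\Gamma=D_4\times D_4$.

{\rm(i)} There is a fixed surjection $\rho_0:\Gal_K\to\Gamma$ such that no algorithm decides, for a surjection $G\to\Gamma$ of finite $2$-groups, whether $\rho_0$ lifts to $G$.

{\rm(ii)} No algorithm decides whether a homogeneous space of $SL_n$ with finite stabilizers, defined over $\Q(t_1,t_2)$, has a $K$-point. Here $n$ is part of the input.
\end{coro}

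\begin{proof}
Part (i) was established in the proof of Theorem \ref{t1.3}.

For (ii), embed $G$ in $SL_n(\Q)$ and let $N$ be the kernel of $G\to\Gamma$. The group $\Gamma$ acts on $SL_n/N$ from the right. The twist of $SL_n/N$ by $\rho_0$ is an explicit homogeneous space over $\Q(t_1,t_2)$. A $K$-point of it is represented by a matrix $g\in SL_n(\overline K)$ such that $\gamma\mapsto g^{-1}\gamma(g)$ takes values in $G$ and lifts $\rho_0$. Since $H^1(K,SL_n)$ is trivial, every lift arises in this way. Now apply (i).
\end{proof}

The next corollary shows that no effective system of obstructions can account for all failures of the lifting property.

\begin{coro}\label{c5.2}
The set of surjections of finite $2$-groups $G\to D_4\times D_4$ without the lifting property is not recursively enumerable.
\end{coro}

\begin{proof}
By the proof of Lemma \ref{l2.5}, the lifting property holds if and only if the morphism $X\to Y$ has a rational section over $\C$. This morphism is defined over $\Q$, so such a section exists over $\C$ if and only if one exists over $\overline{\Q}$. One can search for the latter. Hence the surjections with the lifting property are recursively enumerable. If the others were too, the property would be decidable, contrary to Theorem \ref{t1.3}.
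\end{proof}

\begin{coro}\label{c5.3}
Let $G$ be the group of Theorem \ref{t1.4}.

{\rm(i)} The field $\C(G)$ has a rational overfield of degree a power of $2$ and another of degree a power of $3$. Thus it is $p$-retract rational for every prime $p$, although it is not retract rational.

{\rm(ii)} Over a suitable finitely generated extension $F$ of $\C$, no countable collection of $G$-torsors over open subsets of affine spaces specializes to all $G$-torsors over $F$.
\end{coro}

\begin{proof}
(i) Let $S$ be a Sylow subgroup of $G$. The field $\C(x_g:g\in G)^S$ is rational by Theorem \ref{t2.1} and Proposition \ref{p4.2}, and it has degree $[G:S]$ over $\C(G)$.

(ii) Two rational points of an affine space lie on a line. So the fibres of each torsor in the collection belong to a single $R$-equivalence class. The assertion follows from Theorem \ref{t1.4}(iii).
\end{proof}

\end{document}
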